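\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\title{The orbital counting problem for transverse groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Li}{\mathrm{L}_\Gamma}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}
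\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{cors}{Corollary}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{obs}[teo]{Remark}

\begin{document}
\maketitle

\begin{abstract}
Let $\G$ be a Zariski-dense Borel transverse subgroup of a semisimple real algebraic group, $N(T)$ its orbital counting function for Riemannian balls of the symmetric space, and $h$ its critical exponent. We show that $e^{-hT}N(T)$ always has a finite limit, and we prove the corresponding equidistribution statement. If $\G$ is relatively Anosov, the limit is positive and $e^{-hT}N(T)$ has a complete asymptotic expansion in powers of $1/T$. Both results hold for an arbitrary parabolic subgroup, when distances are measured by the partial Cartan projection.
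\end{abstract}

\section{Introduction}

Let $G$ be a connected noncompact semisimple real algebraic group, $X=G/K$ its symmetric space with an invariant Riemannian metric, and $o=[K]$. Given a discrete subgroup $\G$ of $G$, we want to describe the behavior of
$$\#\{\g\in\G: d_X(o,\g o)\leq T\}$$
as $T\to\infty$.

For lattices the answer is due to Duke--Rudnick--Sarnak \cite{drs} and Eskin--McMullen \cite{em}. In rank one, Roblin \cite{roblin} treats all Zariski-dense discrete groups at once. If $h$ is the critical exponent, the counting function divided by $e^{hT}$ has a finite limit, which is positive exactly when the Bowen--Margulis measure is finite.

In higher rank and infinite covolume, an asymptotic $ce^{hT}$ was found by Quint \cite{quintS} for Schottky groups and by Thirion \cite{thirion} for ping-pong groups. Sambarino \cite[Theorem A]{samb} obtained it, together with equidistribution in the Furstenberg compactification, for Zariski-dense hyperconvex representations of fundamental groups of closed negatively curved manifolds. His proof goes through a local mixing property of the Weyl chamber flow. This approach now covers all Zariski-dense Borel Anosov groups, see Edwards--Lee--Oh \cite{elo1}, Chow--Sarkar \cite{cs1} and Sambarino \cite{samb2}.

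We extend Sambarino's theorem to transverse groups, and we sharpen it to an expansion of arbitrary order. Let us introduce these groups.

Let $a:G\to\fa^+$ be the Cartan projection, $\Pi$ the set of simple roots and $\ii$ the opposition involution. The metric of $X$ induces a scalar product on $\fa$. Fix a nonempty $\theta\subset\Pi$, let $p_\theta$ be the orthogonal projection onto $\fa_\theta=\bigcap_{\alpha\in\Pi-\theta}\ker\alpha$, and write
$$a_\theta=p_\theta\circ a,\qquad |g|=\|a_\theta(g)\|.$$
The main case is $\theta=\Pi$ (the \emph{Borel} case), in which $|g|=d_X(o,go)$. Let $\F$ be the flag space associated to $\bar\theta=\theta\cup\ii\theta$, and $\Li\subset\F$ the limit set of $\G$.

\begin{defi}
A discrete subgroup $\G$ is \emph{$\theta$-transverse} if $\alpha(a(\g))\to\infty$ as $\g\to\infty$ in $\G$, for each $\alpha\in\theta$, and distinct points of $\Li$ are in general position. It is \emph{relatively $\theta$-Anosov} if, in addition, it is hyperbolic relative to a finite (possibly empty) family of finitely generated subgroups, with Bowditch boundary equivariantly homeomorphic to $\Li$.
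\end{defi}

In rank one these are the discrete groups and the geometrically finite groups. Anosov groups, among them the groups of \cite{samb}, are relatively Anosov. Every subgroup of a transverse group is transverse, so a transverse group need not be finitely generated.

The kernel of the action of $G$ on $\F$ meets a $\theta$-transverse group in a finite subgroup, and dividing by this kernel does not change $|\cdot|$. We may and will assume that it is trivial. Thus $G$ has trivial center, and each simple factor of $G$ carries a root of $\theta$. Put
$$N(T)=\#\{\g\in\G:|\g|\leq T\},\qquad h=\limsup_{T\to\infty}\frac{\log N(T)}T.$$
Let $\Xb$ be the Satake compactification of $X$ whose closed orbit is $\F$ (see Section \ref{s:transverse}). For $\theta=\Pi$ it is the Furstenberg compactification.

\begin{teoA}[See Section \ref{s:counting}]
Let $\G$ be a Zariski-dense $\theta$-transverse subgroup of $G$. There exist $c_\G\in[0,\infty)$ and probability measures $\mu,\bar\mu$ on $\Li$ such that
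$$e^{-hT}\sum_{\g\in\G:\,|\g|\leq T}\delta_{\g o}\otimes\delta_{\g^{-1}o}\to c_\G\,\mu\otimes\bar\mu$$
as $T\to\infty$, in the weak-star topology of measures on $\Xb\times\Xb$. If $c_\G>0$, then $\mu$ is a Patterson--Sullivan measure for the growth form of $\G$, and $\bar\mu=\mu$ when $\ii\theta=\theta$.
\end{teoA}

Total masses give a higher rank version of Roblin's alternative.

\begin{cors}
For a Zariski-dense Borel transverse group $\G$, the number of $\g\in\G$ with $d_X(o,\g o)\leq T$ is either asymptotic to $ce^{hT}$ for some $c>0$, or is $o(e^{hT})$.
\end{cors}

Both cases occur already in rank one. Remark \ref{o:constant} gives a formula for $c_\G$, and a necessary and sufficient condition for it to be positive.

\begin{teoB}[See Section \ref{s:counting}]
Let $\G$ be a Zariski-dense relatively $\theta$-Anosov subgroup of $G$. Then $c_\G>0$, and there exist real numbers $c_1,c_2,\ldots$ such that, for every $n\geq0$,
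$$N(T)=e^{hT}\Big(c_\G+\frac{c_1}T+\cdots+\frac{c_n}{T^n}+O(T^{-n-1})\Big).$$
\end{teoB}

The closest earlier results are the following. Edwards--Lee--Oh \cite{elo2} find the asymptotic of $N(T)$ for $\theta$-transverse groups \emph{assuming} local mixing, a hypothesis that holds for $\theta$-Anosov groups. Kim--Oh--Pan \cite{kop} prove local mixing, and deduce counting, for relatively Borel Anosov representations of Fuchsian groups that satisfy a root-balance condition at the cusps. For three classes of such representations, \cite{elo2} obtains a relative error $O(T^{-\eta})$ for some $\eta>0$. For general relatively Anosov groups, Canary--Zhang--Zhu--Zimmer \cite{czzz} count with respect to a linear form of $a_\theta$, which does not cover balls. Complete expansions are known for correlations of smooth functions, in the setting of \cite{kop} and, under a Diophantine condition, for Anosov groups (Guedes Bonthonneau--Lefeuvre--Weich \cite{glw}).

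Theorem A has no mixing, divergence or finiteness hypothesis. In Theorem B the leading term is new in this generality and, to our knowledge, the expansion is new even for Hitchin representations. As in \cite{elo2}, for $\theta\neq\Pi$ the results concern $\|a_\theta\|$ and not the Riemannian distance.

We do not use the Weyl chamber flow. Instead we factor the elements of $\G$ themselves. There is a free subsemigroup $S$ of uniform contractions such that, outside a negligible set, each element of $\G$ is in a unique way the product of an initial piece, an element of $S\cup\{e\}$ and a final piece. Counting then becomes a renewal problem, as in Lalley \cite{lalley} and Quint \cite{quintS}. Countable codings of limit sets with cusps were built by Li--Pan \cite{lp} and in \cite{kop} from the geometry of the cusps, and Skenderi \cite{sk} found free subsemigroups whose critical exponents approach that of the group. Our construction adapts Rivera-Letelier's nice sets \cite{rl} from complex dynamics, and the factorization is modeled on the irreducible decompositions of Ornstein--Zernike theory \cite{civ}.

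Section \ref{s:transverse} contains preliminaries, and Section \ref{s:semigroup} the factorization. In Section \ref{s:renewal} we prove the renewal theorems. Section \ref{s:relative} establishes exponential moments and a bound at large frequencies for relatively Anosov groups. Theorems A and B are proved in the last section.

\section{Transverse groups}\label{s:transverse}

From now on $\G$ is Zariski-dense and $\theta$-transverse. The letters $c,C$ denote positive constants that may change from line to line.

\subsubsection*{The compactification and its cocycle}

For $\alpha\in\bar\theta$, Tits \cite{tits} provides a proximal irreducible representation $g\mapsto g_\alpha$ on a Euclidean space $V_\alpha$, whose highest weight $\chi_\alpha$ is a positive multiple of the fundamental weight of $\alpha$. We choose the scalar product so that $K$ acts by orthogonal maps and $\exp\fa$ by symmetric maps. Then $\log\|g_\alpha\|=\chi_\alpha(a(g))$, and the second singular value of $g_\alpha$ is $e^{-\alpha(a(g))}\|g_\alpha\|$. A flag $x\in\F$ determines equivariantly a line and a hyperplane of $V_\alpha$. If $x$ and $y$ are in general position, the line of $x$ is not contained in the hyperplane of $y$.

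The forms $\chi_\alpha$, $\alpha\in\theta$, vanish on $\fa_\theta^\perp$ and give a basis of $\fa_\theta^*$. Their sum is positive on $\fa^+-\{0\}$, so $|g|\asymp\|a(g)\|$. If $v$ belongs to $\fa_\theta^+=\fa_\theta\cap\fa^+=p_\theta(\fa^+)$, then $\ps v\cdot$ is a nonnegative combination of these forms. Hence $g\mapsto\ps v{a(g)}$ is subadditive. Taking the maximum over unit vectors $v$, so is $g\mapsto|g|$.

The group $G$ acts on tuples $z=(z_\alpha)_{\alpha\in\bar\theta}$ of positive semidefinite symmetric endomorphisms of norm one by
$$(gz)_\alpha=g_\alpha z_\alpha g_\alpha^t/\|g_\alpha z_\alpha g_\alpha^t\|.$$
We identify $o$ with the tuple of identities. The compactification $\Xb$ is the closure of $Go$, with the distance $d$ given by the operator norms. It contains $\F$, a flag being identified with the orthogonal projections onto its lines; see \cite{gjt}. Put
$$\ee(g)=\max_{\alpha\in\bar\theta}e^{-\alpha(a(g))}=\ee(g^{-1}).$$
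Write $g_n=k_n\exp(a(g_n))k_n'$ with $k_n,k_n'\in K$. Then $g_no\to x\in\F$ if and only if $\ee(g_n)\to0$ and the \emph{Cartan flag} of $g_n$, which is the image of the base flag by $k_n$, tends to $x$. The limit set $\Li$ is the set of accumulation points of $\G o$.

Define $\sigma:G\times\Xb\to\fa_\theta$ by $\chi_\alpha(\sigma(g,z))=\frac12\log\|g_\alpha z_\alpha g_\alpha^t\|$ for $\alpha\in\theta$. It extends the Busemann cocycle of $\F$, and
$$\sigma(gg',z)=\sigma(g,g'z)+\sigma(g',z),\qquad\sigma(g,o)=a_\theta(g).$$

\begin{lema}\label{l:contraction}
Let $x,y\in\F$ be in general position. There are neighborhoods $W_x,W_y$ of $x,y$ in $\Xb$ and a constant $C_0$ such that, if $g^{-1}o\in W_y$, then on $W_x$:
\begin{itemize}
\item[i)] $\|\sigma(g,\cdot)-a_\theta(g)\|\leq C_0$, and $\sigma(g,\cdot)$ is $C_0$-Lipschitz;
\item[ii)] $d(gz,go)\leq C_0\ee(g)$, and $z\mapsto gz$ is $C_0\ee(g)$-Lipschitz.
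\end{itemize}
Moreover, for each $f\in G$ there is $C_f$ such that $d(gfo,go)\leq C_f\ee(g)$ for all $g\in G$.
\end{lema}

\begin{proof}
The Cartan decomposition gives $g_\alpha/\|g_\alpha\|=R+E$, where $\|E\|\leq\ee(g)$ and $R$ has rank one and norm one. The kernel of $R$ is the hyperplane of the Cartan flag of $g^{-1}$. One has $Rz_\alpha R^t=j(z_\alpha)RR^t$ for a linear form $j$ of norm one. If $W_x$ and $W_y$ are small, then $\ee(g)$ is small and, by general position, $j(z_\alpha)\geq c$ on $W_x$. The map
$$z\mapsto j(z_\alpha)^{-1}(R+E)z_\alpha(R+E)^t-RR^t$$
then has supremum and Lipschitz constant $O(\ee(g))$ on $W_x$. Taking norms gives i), and normalizing gives ii). For the last statement, $(fo)_\alpha$ is positive definite, so $j((fo)_\alpha)$ has a positive lower bound independent of $g$.
\end{proof}

In particular, for $\g_n\to\infty$ in $\G$ and $z_n\in\Xb$,
\begin{equation}\label{e:convergence}
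\g_n^{\pm1}o\to y^\pm\ \text{ and }\ z_n\to x\in\Li-\{y^-\}\quad\Longrightarrow\quad\g_nz_n\to y^+.
\end{equation}

\begin{lema}\label{l:minimal}
The action of $\G$ on $\Li$ is minimal, and some point of $\Li$ has trivial stabilizer.
\end{lema}

\begin{proof}
Every orbit in $\Li$ is Zariski-dense in $\F$, hence infinite, hence dense in $\Li$ by (\ref{e:convergence}). Finitely many translates of a nonempty open subset of $\Li$ therefore cover $\Li$, so this subset is Zariski-dense in the irreducible variety $\F$. The fixed set of a nontrivial element is thus nowhere dense in $\Li$, and Baire's theorem applies.
\end{proof}

\subsubsection*{The growth form}

For $v\in\fa^+-\{0\}$, the growth indicator $\psi(v)$ is $\|v\|$ times the infimum, over open cones $\mathscr C\ni v$, of the exponential growth rate of $\#\{\g:a(\g)\in\mathscr C,\ \|a(\g)\|\leq T\}$.

\begin{teo}[Quint \cite{quintD}]
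The growth indicator $\psi:\fa^+\to\R\cup\{-\infty\}$ of a Zariski-dense discrete group is concave, upper semicontinuous, and positive on a nonempty open cone.
\end{teo}

\begin{lema}\label{l:form}
One has $0<h<\infty$, and there is a unit vector $u\in\fa_\theta^+$ such that the \emph{growth form} $\Theta=h\ps u\cdot$ satisfies
$$\sum_{\g\in\G}e^{-\Theta(a(\g))-\delta|\g|}<\infty\quad\text{for all }\delta>0.$$
\end{lema}

\begin{proof}
Let $h'>0$ be the maximum of $\psi$ on $\{v\in\fa^+:\|p_\theta v\|=1\}$, attained at $v_0$, and let $u=p_\theta v_0$. The definition of $\psi(v_0)$ gives $h\geq h'$. For $v\in\fa^+$ and $t>0$, concavity gives $h'+t\psi(v)\leq\psi(v_0+tv)\leq h'\|u+tp_\theta v\|$. Letting $t\to0$ we get $\psi\leq h'\ps u\cdot$. Covering $\fa^+$ by finitely many small cones, we obtain the convergence of the series with $h'$ in place of $h$. This implies $h\leq h'$.
\end{proof}

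We write
$$\ell(\g)=\Theta(a(\g)),\qquad w(\g)=e^{-\ell(\g)},$$
and we call $w(E)=\sum_{\g\in E}w(\g)$ the \emph{weight} of $E\subset\G$. The function $\ell$ is nonnegative and subadditive. It is proper on $\G$, because $\chi_\alpha\geq c\alpha$ on $\fa^+$. Since $\ell(\g)\leq h|\g|$, dominated convergence shows that
\begin{equation}\label{e:negligible}
w(E)<\infty\quad\Longrightarrow\quad\#\{\g\in E:|\g|\leq T\}=o(e^{hT}).
\end{equation}

Finally, let $\lambda(g)=\lim a(g^n)/n$ be the Jordan projection and $\lambda_\theta=p_\theta\circ\lambda$. An element is \emph{loxodromic} if $\lambda(g)$ is interior to $\fa^+$.

\begin{teo}[See Benoist--Quint {\cite[Theorems 6.36 and 7.4]{bq}}]\label{t:benoist}
A Zariski-dense subsemigroup $S$ of $G$ contains loxodromic elements, and the vectors $\lambda(ss')-\lambda(s)-\lambda(s')$, for $s,s'\in S$, generate a dense subgroup of $\fa$.
\end{teo}

\section{A free subsemigroup of $\G$}\label{s:semigroup}

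Fix distinct points $x^+,x^-\in\Li$, where $x^+$ has trivial stabilizer. Let $B^\pm(r)$ be the open ball of radius $r$ about $x^\pm$ in $\Xb$. Fix also disjoint closed balls $B^\pm$ about $x^\pm$, not containing $o$, such that Lemma \ref{l:contraction} holds for $(B^+,B^-)$ and for $(B^-,B^+)$.

\subsubsection*{Nested neighborhoods}

\begin{defi}
An element $g\in\G$ is \emph{forward} if $\ell(g)\geq h(C_0+1)$ and, for both signs, $g^{\pm1}$ maps $B^\pm\cup\{o\}$ into $B^\pm$ and is $\frac1{10}$-Lipschitz on $B^\pm$. An element $g\neq e$ of $\G$ is an \emph{$r$-return} if $gB^+(r)$ meets $B^+(r)$ and $gB^-(r)$ meets $B^-(r)$.
\end{defi}

By Lemma \ref{l:contraction},
\begin{equation}\label{e:additive}
\ell(gg')\geq\ell(g)+\ell(g')-hC_0\quad\text{if } g^{-1}o\in B^-\text{ and }g'o\in B^+.
\end{equation}
Forward elements therefore form a semigroup, in which $\ell(gg')$ exceeds both $\ell(g)$ and $\ell(g')$. This semigroup does not contain $e$.

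\begin{lema}\label{l:returns}
Let $r_1>0$. If $r$ is small enough then, for each $r$-return $g$, one of $g,g^{-1}$ is forward and maps $B^+$ into $B^+(r_1)$.
\end{lema}

\begin{proof}
Let $g_n$ be an $r_n$-return, with $r_n\to0$. An element that occurs infinitely often in this sequence would fix $x^+$. So $g_n\to\infty$, and along a subsequence $g_n^{\pm1}o\to y^\pm$. If $y^-\neq x^+$, then (\ref{e:convergence}) gives $y^+=x^+$, and (\ref{e:convergence}) for $g_n^{-1}$ then gives $y^-=x^-$. If $y^-=x^+$, then (\ref{e:convergence}) with $x=x^-$ gives $y^+=x^-$. Up to inverting $g_n$, we thus have $y^\pm=x^\pm$. Lemma \ref{l:contraction} now shows that $g_n$ has the required properties for large $n$.
\end{proof}

The next construction follows the idea of nice sets \cite{rl}.

\begin{prop}\label{p:nice}
For every small enough $r$, there are open sets $U^\pm$ with $B^\pm(r)\subset U^\pm\subset B^\pm(2r)$ and the following property. If $g\in\G-\{e\}$, $gU^+$ meets $U^+$ and $gU^-$ meets $U^-$, then $g$ or $g^{-1}$ belongs to the semigroup
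$$S=\{s\in\G\text{ forward}:\ sU^+\subset U^+,\ s^{-1}U^-\subset U^-\}.$$
\end{prop}

\begin{proof}
Take $r$ such that $B^\pm(3r)\subset B^\pm$ and Lemma \ref{l:returns} applies to $3r$-returns. Let $\mathscr R$ be the set of forward $2r$-returns. For $g\in\mathscr R$, the set $g^{-1}B^-(2r)$ has diameter less than $r$ and meets $B^-(2r)$, so $g^{-1}x^-\in B^-(3r)$.

Let $g_0\neq g_1$ in $\mathscr R$ satisfy $\ell(g_0)\leq\ell(g_1)$. We claim that
\begin{equation}\label{e:nested}
g_1B^+(3r)\cap g_0B^+(2r)\neq\emptyset\quad\Longrightarrow\quad g_1B^+(3r)\subset g_0B^+(3r).
\end{equation}
Indeed, $k=g_0^{-1}g_1$ sends $g_1^{-1}x^-$ to $g_0^{-1}x^-$, so it is a $3r$-return. If $k^{-1}$ were forward, we would have $\ell(g_0)=\ell(g_1k^{-1})>\ell(g_1)$. Hence $k$ is forward. The set $kB^+(3r)$ has diameter less than $r$ and meets $B^+(2r)$, which proves (\ref{e:nested}).

Call a finite set $\mathscr C\subset\mathscr R$ \emph{connected} if the intersection graph of the sets $gB^+(2r)$, $g\in\mathscr C$, is connected. In that case the union of these sets lies in $g_0B^+(3r)$, where $g_0$ minimizes $\ell$ on $\mathscr C$. This follows by induction on $\#\mathscr C$: the union over a component of $\mathscr C-\{g_0\}$ lies in some $g_1B^+(3r)$ and meets $g_0B^+(2r)$, so (\ref{e:nested}) applies. In particular, the union has diameter less than $r$.

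Let $U^+$ be the union of $B^+(r)$ and of all the sets $gB^+(2r)$, $g\in\mathscr R$, that are joined to $B^+(r)$ by a finite chain of such sets, each meeting the next. By the previous paragraph, $U^+\subset B^+(2r)$. Define $U^-$ in the same way from the sets $g^{-1}B^-(2r)$. The symmetric argument gives $U^-\subset B^-(2r)$.

An element $g$ as in the statement is a $2r$-return, so we can assume $g\in\mathscr R$. Then $gB^+(2r)$ meets $U^+$, and is thus contained in $U^+$. Likewise $g^{-1}B^-(2r)\subset U^-$. Hence $g\in S$.
\end{proof}

The following lemma is in the spirit of Abels--Margulis--Soifer \cite{ams}.

\begin{lema}\label{l:ams}
There is a finite set $F\subset\G$ such that $F\g F$ meets $S$ for every $\g\in\G$. In particular, $S$ is Zariski-dense.
\end{lema}

\begin{proof}
By Lemma \ref{l:contraction} there is $r'>0$ such that every $g\in\G$ with $g^{\pm1}o\in B^\pm(2r')$ lies in $S$. By minimality there is a finite set $F$ such that, for all but finitely many $\g$, one has $f\g o\in B^+(r')$ and $f'^{-1}\g^{-1}o\in B^-(r')$ for some $f,f'\in F$. The last statement of Lemma \ref{l:contraction} then gives $f\g f'\in S$, again with finitely many exceptions. We enlarge $F$ to take care of these. Finitely many two-sided translates of the Zariski closure of $S$ now cover the irreducible variety $G$.
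\end{proof}

\subsubsection*{Unique factorization}

Let $\sP=\{p\in\G:p^{-1}o\in U^-\}$ and $\sQ=\{q\in\G:qo\in U^+\}$. These sets are nonempty, $\sP S\subset\sP$ and $S\sQ\subset\sQ$. A \emph{cut} of $\g$ is an element $\eta\in\sP$ with $\eta^{-1}\g\in\sQ$. Let $\cN$ be the set of elements without cuts, and put
$$\cA=S-SS,\qquad\cI=\sP-\sP S,\qquad\cJ=\sQ-S\sQ.$$

\begin{prop}\label{p:factorization}
Every $\g\in\G-\cN$ can be written in exactly one way as
$$\g=p\,g_1\cdots g_n\,q,\qquad n\geq0,\quad p\in\cI,\quad g_i\in\cA,\quad q\in\cJ,$$
and $n+1$ is its number of cuts. The semigroup $S$ is free on $\cA$.
\end{prop}

\begin{proof}
By (\ref{e:additive}), a cut of $\g$ satisfies $\ell(\eta)\leq\ell(\g)+hC_0$, so there are finitely many. If $\eta\neq\eta'$ are cuts, then $\eta^{-1}\eta'$ sends $\eta'^{-1}o$ to $\eta^{-1}o$, and $\eta'^{-1}\g o$ to $\eta^{-1}\g o$. By Proposition \ref{p:nice}, the relation $\eta^{-1}\eta'\in S$ is a strict total order on the cuts.

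Consequently, factorizations $\g=pg_1\cdots g_nq$ with $p\in\sP$, $g_i\in S$ and $q\in\sQ$ correspond bijectively to nonempty sets of cuts $\{p,pg_1,\ldots,pg_1\cdots g_n\}$. Such a set contains all the cuts if and only if $p\in\cI$, $g_i\in\cA$ and $q\in\cJ$. For the last statement, fix $p\in\cI$ and $q\in\cJ$. If $s\in S$, the first and last cuts of $psq$ are $p$ and $ps$, and we apply the first statement to $psq$.
\end{proof}

For $\eps>0$, an \emph{$\eps$-cut} of $\g$ is an element $\eta\in\G$ with $\eta^{-1}o\in B^-(\eps)$ and $\eta^{-1}\g o\in B^+(\eps)$. Let $\G(\eps,k)$ be the set of elements having at most $k$ $\eps$-cuts. Every $r$-cut is a cut. Hence, for $p\in\cI$ and $q\in\cJ$,
\begin{equation}\label{e:pieces}
\cN\cup\cI q\cup p\cJ\cup p\cA q\subset\G(r,2).
\end{equation}

\begin{lema}\label{l:weights}
One has $w(\cA^n)\leq1$ for all $n$, and $w(\G(\eps,k))<\infty$ for all $\eps$ and $k$. In particular $\cN$, $\cI$ and $\cJ$ have finite weight.
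\end{lema}

\begin{proof}
Let $\delta>0$. By freeness and subadditivity, every power of $\sum_{s\in\cA^n}w(s)e^{-\delta|s|}$ is bounded by the series of Lemma \ref{l:form}. This sum is thus at most $1$, and we let $\delta\to0$.

The set $\G(\eps,k)$ does not depend on $r$, so to study it we may take $4r\leq\eps$. Fix $p\in\cI$ and $q\in\cJ$. For $\g\in\G(\eps,k)$, choose $f,f'\in F$ and $n$ with $f\g f'\in\cA^n$. The element $\g'=pf\g f'q$ has $n+1$ cuts. If $\eta'$ is one of them and $\eta=(pf)^{-1}\eta'$, then
$$\eta^{-1}o=\eta'^{-1}(pf)o,\qquad\eta^{-1}\g o=\eta'^{-1}\g'(f'q)^{-1}o.$$
By the last statement of Lemma \ref{l:contraction}, $\eta$ is an $\eps$-cut of $\g$, unless $\eta'^{-1}$ or $\eta'^{-1}\g'$ lies in a finite set independent of $\g$. So $n$ is bounded by some $n_0$ independent of $\g$. Since $w(\g)\leq Cw(f\g f')$, we get $w(\G(\eps,k))\leq C(\#F)^2n_0$. The last statement follows from (\ref{e:pieces}).
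\end{proof}

\section{Renewal theorems}\label{s:renewal}

In this section we assume that $w(S)=\infty$. By (\ref{e:additive}) one has $w(\cA^{n+n'})\leq Cw(\cA^n)w(\cA^{n'})$. The divergence then forces $w(\cA^n)\geq1/C$ for all $n$, so $w(\cA^n)\asymp1$.

\subsubsection*{Transfer operators}

Write $B=B^+$. Operators act on the Banach space of complex Lipschitz functions on $B$. Let
$$Lf(z)=\sum_{g\in\cA}e^{-\Theta(\sigma(g,z))}f(gz).$$
By Lemma \ref{l:contraction}, the functions $L^n1$ are uniformly Lipschitz and $L^n1\asymp1$. A limit point of their Ces\`aro means is a positive Lipschitz function $H$ with $LH=H$. For $s\in S$, put
$$\pi_s(z)=e^{-\Theta(\sigma(s,z))}H(sz)/H(z).$$
Then $\pi_s\asymp w(s)$ and $\Lip\pi_s\leq Cw(s)$, uniformly in $s$. Moreover $\pi_{ss'}(z)=\pi_s(s'z)\pi_{s'}(z)$ and $\sum_{s\in\cA^n}\pi_s=1$. For $\xi\in\fa_\theta$, let
$$P_\xi f(z)=\sum_{g\in\cA}\pi_g(z)e^{i\ps\xi{\sigma(g,z)}}f(gz).$$
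Writing $P_\xi^n$ as a sum over $\cA^n$, we obtain
\begin{equation}\label{e:LY}
\|P_\xi^nf\|_\infty\leq\|f\|_\infty,\qquad\Lip(P_\xi^nf)\leq C_1(1+\|\xi\|)\|f\|_\infty+10^{-n}\Lip f.
\end{equation}
Each $s\in S$ has a unique fixed point $z_s$ in $B$. Since $\sigma(s^n,z_s)=a_\theta(s^n)+O(1)$, one has $\sigma(s,z_s)=\lambda_\theta(s)$.

\begin{lema}\label{l:spectrum}
For $\xi\neq0$, the operator $1-P_\xi$ is invertible. There is a probability measure $\nu$ on $B\cap\F$ such that $\|P_0^nf-\nu(f)\|\leq Ce^{-cn}\|f\|$ in the Lipschitz norm. The support of $\nu$ is $S$-invariant.
\end{lema}

\begin{proof}
By (\ref{e:LY}) and Hennion's theorem \cite{hennion}, $P_\xi$ has bounded powers and essential spectral radius at most $1/10$. Suppose that $P_\xi f=e^{i\vartheta}f$ with $f\neq0$. At a point $z$ where $|f|$ is maximal, convexity gives
$$e^{i\ps\xi{\sigma(s,z)}}f(sz)=e^{in\vartheta}f(z)\quad\text{for all }s\in\cA^n.$$
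The closed set of such points is thus $S$-invariant, and contains every $z_s$. Hence $\ps\xi{\lambda(s)}\equiv n\vartheta$ modulo $2\pi$ for $s\in\cA^n$. Theorem \ref{t:benoist} gives $\xi=0$, and then $e^{i\vartheta}=1$. The same argument applied to $f-f(z_s)$ shows that $f$ is constant.

This proves the invertibility and the exponential convergence. The limit $\nu$ is carried by the closed $S$-invariant set $B\cap\F$. Its support is $S$-invariant because $\nu=\sum_{g\in\cA}g_*(\pi_g\nu)$.
\end{proof}

Let $\PP_z$ be the probability on $\cA^{\mathbb N}$ for which a sequence starts with $g_1,\ldots,g_n$ with probability $\pi_{g_n\cdots g_1}(z)$. Put
$$z_n=g_n\cdots g_1z,\qquad\Sigma_n=\sigma(g_n\cdots g_1,z)=t_nu+v_n,$$
where $v_n$ lies in the orthogonal complement $u^\perp$ of $u$ in $\fa_\theta$. The definition of forward elements gives $t_{n+1}\geq t_n+1$. We write $\PP$ and $\EE$ when $z$ is distributed according to $\nu$, and we put
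$$m=\EE t_1\in[1,\infty].$$

By Lemma \ref{l:spectrum}, the increments of $\Sigma_n$ are stationary and ergodic under $\PP$. One has $\PP_z\leq C\PP_{z'}$ for all $z,z'$, and changing $z$ changes $\Sigma_n$ by at most $2C_0$. The almost sure limits given by Birkhoff's theorem for $\Sigma_n/n$ therefore hold under every $\PP_z$.

Let $\sG_{z,T}$ be the sum over $n\geq0$ of the laws of $(z_n,\,t_n-T,\,v_n/\sqrt T)$ under $\PP_z$. For all $j\in\R$,
\begin{equation}\label{e:slab}
\sG_{z,T}\big(B\times[j,j+1)\times u^\perp\big)\leq1.
\end{equation}

\subsubsection*{Infinite mean}

We adapt the classical argument of Erd\H{o}s, Feller and Pollard, see \cite[Chapter XI]{feller}.

\begin{prop}\label{p:infinite}
If $m=\infty$, then $\sG_{z,T}(B\times[-j,j]\times u^\perp)\to0$ as $T\to\infty$, for all $z$ and $j$.
\end{prop}

\begin{proof}
Let $\Phi(z,T)=\EE_z\sum_{n\geq0}\max(0,1-|t_n-T|)$. It suffices to show that $M=\limsup_{T\to\infty}\max_z\Phi(z,T)$ vanishes. By (\ref{e:slab}) and the Lipschitz bounds on $\pi_s$ and $\sigma(s,\cdot)$, the function $\Phi$ is bounded and Lipschitz. For $T\geq1$ it satisfies $\Phi(z,T)=\EE_z\Phi(z_1,T-t_1)$.

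Choose $T_j\to\infty$ such that $\Phi(\cdot,T_j+\cdot)$ converges locally uniformly to a function $\Phi_\infty\leq M$, with $\Phi_\infty(z,0)=M$ for some $z$. The limit satisfies the same equation on all of $B\times\R$. Hence $\Phi_\infty(sz,-\ps u{\sigma(s,z)})=M$ for all $s\in S$. Take $s=g^k$ for a fixed $g\in\cA$, and let $\tau=\ps u{\lambda(g)}\geq1$. Comparing $\PP_{g^kz}$ with $\PP_z$, we find $D$ such that, for every $k\geq1$,
$$\liminf_{j\to\infty}\sum_n\PP_z(|t_n-T_j+k\tau|\leq D)\geq cM.$$

Given $g_1,\ldots,g_n$, the probability that $t_{n+1}-t_n>t$ is at least $c\,\PP(t_1>t+2C_0)$. The events $\{t_n\leq T_j<t_{n+1}\}$ are disjoint, and the intervals $[k\tau-D,k\tau+D]$ have bounded overlap. Fatou's lemma gives
$$1\geq cM\sum_{k\geq D}\PP(t_1>k\tau+D+2C_0).$$
The series diverges since $m=\infty$, so $M=0$.
\end{proof}

\subsubsection*{Finite mean}

Assume now that $\EE\|\Sigma_1\|<\infty$ and $\EE v_1=0$. We use the perturbation method of Guivarc'h--Hardy \cite{gh} and Babillot \cite{babillot}. The $k$-th derivative in $\xi$ of the term $g$ of $P_\xi$ has norm $O(w(g)|g|^k)$, locally uniformly. Hence $\xi\mapsto P_\xi$ is of class $\mathrm C^1$. For small $\xi$,
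$$P_\xi^n=\rho(\xi)^nE_\xi+O(e^{-cn}),$$
where the eigenvalue $\rho(\xi)$ and the projection $E_\xi$ are of class $\mathrm C^1$. One has $|\rho|\leq1$, $\rho(-\xi)=\overline{\rho(\xi)}$, $E_0f=\nu(f)$ and $d\rho(0)=im\ps u\cdot$.

If $\EE\|v_1\|^2<\infty$, the restriction of $\xi\mapsto P_\xi$ to $u^\perp$ is of class $\mathrm C^2$. There is then a nonnegative quadratic form $Q$ on $u^\perp$ such that
\begin{equation}\label{e:Q}
\rho(\xi)=1-Q(\xi)/2+o(\|\xi\|^2)\qquad(\xi\in u^\perp).
\end{equation}
Otherwise, the next lemma applies to all $\xi$ outside a proper subspace of $u^\perp$.

\begin{lema}\label{l:variance}
Let $\xi\in u^\perp$ satisfy $\EE\ps\xi{v_1}^2=\infty$. If $\xi_T\in\fa_\theta$ and $\sqrt T\xi_T\to\xi$, then $T(1-|\rho(\xi_T)|)\to\infty$.
\end{lema}

\begin{proof}
The eigenfunction $f=E_{\xi_T}1$ equals $1+O(T^{-1/2})$. Let $Y=e^{i\ps{\xi_T}{\Sigma_1}}$. Since $\EE_z[Yf(z_1)]=\rho(\xi_T)f(z)$ and $\nu$ is stationary,
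$$(1-|\rho(\xi_T)|^2)\,\nu(|f|^2)=\int\Var_z(Yf(z_1))\,d\nu(z)\geq\frac12\int\Var_z(Y)\,d\nu(z)-\frac CT.$$
Now $\Var_z(Y)=\sum_{g,g'\in\cA}\pi_g(z)\pi_{g'}(z)\big(1-\cos\ps{\xi_T}{\sigma(g,z)-\sigma(g',z)}\big)$. Multiply by $T$ and apply Fatou's lemma.
\end{proof}

\begin{teo}\label{t:renewal}
Assume that $\EE\|\Sigma_1\|<\infty$ and $\EE v_1=0$, and let $z\in B$. If $\EE\|v_1\|^2<\infty$, then $\sG_{z,T}$ converges vaguely to $m^{-1}\nu\otimes\Leb\otimes\mathsf N$, where $\mathsf N$ is the centered Gaussian law on $u^\perp$ with covariance $Q/m$. Otherwise $\sG_{z,T}$ converges vaguely to $0$.
\end{teo}

\begin{proof}
Let $f$ be Lipschitz, $\xi\in u^\perp$, and $\phi(t)=\int\hat\phi(\omega)e^{i\omega t}d\omega$ with $\hat\phi$ smooth and compactly supported. Consider
$$J_T=\sum_{n\geq0}\EE_z\big[f(z_n)\,\phi(t_n-T)\,e^{i\ps\xi{v_n}/\sqrt T}\big].$$
Let $J_T'$ be the same sum, with the $n$-th term multiplied by $(n/T)e^{-n/T}$. Since $t_n/n\to m$ almost surely and $t_{n+1}\geq t_n+1$, bounded convergence gives
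\begin{equation}\label{e:J}
J'_T-m^{-1}e^{-1/m}J_T\to0.
\end{equation}
The extra factor squares the resolvent. With $P=P_{\omega u+\xi/\sqrt T}$,
$$J_T'=\frac1T\int\hat\phi(\omega)e^{-i\omega T}\,\big[e^{-1/T}P(1-e^{-1/T}P)^{-2}f\big](z)\,d\omega.$$
Fix a small $\delta>0$. By Lemma \ref{l:spectrum} the integrand is bounded on $|\omega|\geq\delta$, for large $T$. Thus
\begin{equation}\label{e:Jprime}
J'_T=\frac1T\int_{-\delta}^\delta\hat\phi(\omega)e^{-i\omega T}\,\frac{e^{-1/T}\rho\,Ef(z)}{(1-e^{-1/T}\rho)^2}\,d\omega+O(1/T),
\end{equation}
where $\rho$ and $E$ are evaluated at $\omega u+\xi/\sqrt T$.

On this interval $\partial_\omega\im\rho\geq m/2$. So $\im\rho$ has a unique zero $\omega_T$, and $|\omega_T|\leq2|\im\rho(\xi/\sqrt T)|$. Hence $\omega_T=o(T^{-1/2})$, and even $\omega_T=o(1/T)$ when (\ref{e:Q}) holds. For $\omega=\omega_T+y/T$ one has
$$T|1-e^{-1/T}\rho|\geq c\big(1+|y|+T(1-|\rho|)\big).$$
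We can therefore apply dominated convergence to (\ref{e:Jprime}) in the variable $y$.

If $\EE\ps\xi{v_1}^2=\infty$, Lemma \ref{l:variance} gives $J_T'\to0$. If $\EE\|v_1\|^2<\infty$, then $T(1-e^{-1/T}\rho)\to1+Q(\xi)/2-imy$, and
$$J'_T\to\hat\phi(0)\nu(f)\int_\R\frac{e^{-iy}\,dy}{(1+Q(\xi)/2-imy)^2}=\frac{2\pi\hat\phi(0)\nu(f)}{m^2}\,e^{-(1+Q(\xi)/2)/m}.$$
By (\ref{e:J}), $J_T$ tends to $0$ in the first case, and to $m^{-1}\nu(f)e^{-Q(\xi)/2m}\int\phi$ in the second.

These limits extend to continuous compactly supported $\phi$, by (\ref{e:slab}) and approximation in the norm $\sum_{j\in\mathbb Z}\sup_{[j,j+1]}|\phi|$. For $f,\phi\geq0$, the function $\xi\mapsto J_T$ is the Fourier transform of a positive measure on $u^\perp$ of bounded mass. If $\EE\|v_1\|^2<\infty$, we conclude by L\'evy's continuity theorem. Otherwise $J_T\to0$ for almost every $\xi$, and integration against a Gaussian shows that these measures tend vaguely to $0$.
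\end{proof}

\section{Relatively Anosov groups}\label{s:relative}

In this section $\G$ is relatively $\theta$-Anosov. We use two known facts.

\begin{teo}[Zhu--Zimmer \cite{zz}]\label{t:zz}
There are $c,C>0$ such that $\alpha(a(\g))\geq c|\g|-C$ for all $\alpha\in\theta$ and $\g\in\G$.
\end{teo}

\begin{teo}[Canary--Zhang--Zimmer \cite{czz}]\label{t:czz}
Let $\varphi\in\fa_\theta^*$. If the series $\sum_{\g\in\G}e^{-t\varphi(a_\theta(\g))}$ has a finite critical exponent, then its restriction to each peripheral subgroup has a strictly smaller one.
\end{teo}

\subsubsection*{Exponential moments}

Theorem \ref{t:zz} gives $\ell(\g)\geq c|\g|-C$. By Lemma \ref{l:form}, the critical exponent of $\ell$ is then at most $1$. Put $w_\delta=e^{-(1-\delta)\ell}$. By Theorem \ref{t:czz}, the peripheral subgroups have finite $w_\delta$-weight for small $\delta>0$.

The next statement is an analogue of Yang's growth gap for barrier-free elements \cite{yang}. Here it follows from Lemma \ref{l:weights} by submultiplicativity.

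\begin{prop}\label{p:gap}
For all $\eps$ and $k$, there is $\delta>0$ such that $w_\delta(\G(\eps,k))<\infty$.
\end{prop}

\begin{proof}
Let $Y$ be the cusped space of Groves--Manning \cite{gm}. It is a proper hyperbolic graph, obtained by attaching combinatorial horoballs to a Cayley graph of $\G$ along the peripheral cosets, and $\partial Y=\Li$. A sequence $\g_n$ tends to $x\in\partial Y$ if and only if $\g_no\to x$ in $\Xb$, because (\ref{e:convergence}) holds in both compactifications. Let $\Delta$ be the union of the symmetric generating set and of the peripheral subgroups. Two elements of $\G$ visited consecutively by a geodesic differ by an element of $\Delta$.

Call a product $\g_1\cdots\g_n$ \emph{geodesic} if $e,\g_1,\g_1\g_2,\ldots,\g_1\cdots\g_n$ lie in this order on a geodesic of $Y$. We need two properties.

\smallskip
a) \emph{There is $C_2$ such that $\ell(\g_1\g_2)\geq\ell(\g_1)+\ell(\g_2)-C_2$ for geodesic products.}

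Consider a sequence of geodesic products whose defect tends to infinity. By subadditivity, both factors tend to infinity. Along a subsequence, $\g_1^{-1}$ and $\g_2$ converge to points of $\Li$. These points are distinct, since a geodesic from $\g_1^{-1}$ to $\g_2$ passes through $e$. This contradicts Lemma \ref{l:contraction} i).

\smallskip
b) \emph{There are $\eps',D>0$ such that, if $\g=\g_1\g_2\g_3$ is geodesic and $\eta$ is an $\eps'$-cut of $\g_2$, then $\g_1\eta$ is an $\eps$-cut of $\g$, within distance $D$ of the segment $[\g_1,\g_1\g_2]$.}

Indeed, the points $\eta^{-1}\g_1^{-1}$, $\eta^{-1}$, $\eta^{-1}\g_2$, $\eta^{-1}\g_2\g_3$ lie in this order on a geodesic. As $\eps'\to0$ the middle two tend to $x^-$ and $x^+$, so the segment joining them passes within a bounded distance of $e$. The outer two then also tend to $x^-$ and $x^+$.

\smallskip
Let $R$ be large, $E_0=\{\g:\ell(\g)<R\}$, which is finite, and $E=E_0\Delta-E_0$. Put $E'=E\cap\G(\eps',0)$. By Lemma \ref{l:weights} we can fix $R$ such that $w(E')<e^{-C_2}/4$. As $w_\delta(E)<\infty$ for small $\delta$, dominated convergence provides such a $\delta>0$ with $w_\delta(E')<e^{-C_2}/2$.

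Let $\g\in\G(\eps,k)$. Follow a geodesic from $e$ to $\g$, and start a new factor each time the current one leaves $E_0$. This gives a geodesic product $\g=\g_1\cdots\g_n\g'$ with $\g_i\in E$ and $\g'\in E_0$. By b), at most $k'=k\lceil2D+2\rceil$ of the factors $\g_i$ lie outside $E'$. By a),
$$w_\delta(\G(\eps,k))\leq C\sum_{n\geq0}(n+1)^{k'}2^{-n}<\infty.\qedhere$$
\end{proof}

By (\ref{e:pieces}), there is thus $\delta_0>0$ such that
\begin{equation}\label{e:moments}
\sum_{\g\in\cN\cup\cI\cup\cA\cup\cJ}w(\g)e^{2\delta_0|\g|}<\infty.
\end{equation}
Extend the scalar product bilinearly to $\fa_\theta\otimes\C$. The operators
$$L_\zeta f(z)=\sum_{g\in\cA}e^{-\ps{hu+\zeta}{\sigma(g,z)}}f(gz)$$
depend holomorphically on $\zeta$ for $\|\re\zeta\|<\delta_0$.

\begin{cor}\label{c:positive}
One has $w(S)=\infty$, $\EE\|\Sigma_1\|^2<\infty$ and $\EE v_1=0$.
\end{cor}

\begin{proof}
Let $\zeta$ be real and small. If $\sum_nL_\zeta^n1$ converges, then so does $\sum_{\g\in\G}e^{-\|hu+\zeta\|\,|\g|}$ by Lemma \ref{l:ams}, and hence $\|hu+\zeta\|\geq h$.

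If $w(S)<\infty$, then $\|L_\zeta^n1\|_\infty<1$ for $\zeta=0$ and some $n$. This persists for a small negative multiple $\zeta$ of $u$, a contradiction. So $w(S)=\infty$, and the second moment is finite by (\ref{e:moments}).

The operator $L_\zeta$ is conjugate to $P_{i\zeta}$ by multiplication by $H$. Its leading eigenvalue is $1-\ps\zeta{\EE\Sigma_1}+O(\|\zeta\|^2)$. If $\EE v_1\neq0$, there is $\zeta$ with $\ps\zeta u<0<\ps\zeta{\EE\Sigma_1}$. A small positive multiple of $\zeta$ gives the same contradiction.
\end{proof}

\subsubsection*{Oscillation of the cocycle}

We now prepare a bound for $(1-P_\xi)^{-1}$ at large $\xi$. The mechanism, cancellation between two inverse branches, is that of Dolgopyat \cite{dolgopyat}; see \cite{cs2,kop} for versions in higher rank. A logarithmic loss is harmless for us, and this allows an argument which is uniform in the direction of $\xi$.

Identify an open Schubert cell containing $x^+$ with a nilpotent Lie algebra, by the exponential map. Let $\Omega$ be an open Euclidean ball about $x^+$ in this chart, of diameter at most $1$ and with closure in $B$. By Lemma \ref{l:returns} we can assume that $r$ was chosen so small that $S\cdot(B\cap\F)$ lies in a compact subset of $\Omega$. Then $\supp\nu\subset\Omega$.

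Let $\mathscr E$ be the family of functions on $\Omega$ of the form
$$F_{\xi,s,s'}=\ps\xi{\sigma(s,\cdot)-\sigma(s',\cdot)},\qquad\xi\in\fa_\theta,\quad s,s'\in S,$$
and put $[F]=\sup_\Omega\|dF\|$. The family is $S$-invariant, since $F_{\xi,s,s'}\circ g=F_{\xi,sg,s'g}$.

\begin{lema}\label{l:family}
The following hold, uniformly for $F\in\mathscr E$ and $\xi\in\fa_\theta$.
\begin{itemize}
\item[i)] For $s\in\cA^n$ with $n\geq1$, one has $e^{-C|s|}[F]\leq[F\circ s]\leq C10^{-n}[F]$.
\item[ii)] $\iint|F(x)-F(x')|^2d\nu(x)d\nu(x')\geq c[F]^2$.
\item[iii)] For $n$ large, the sum of $w(s)w(s')$ over the pairs $s,s'\in\cA^n$ with $[F_{\xi,s,s'}]\geq c\|\xi\|$ is at least $c$.
\end{itemize}
\end{lema}

\begin{proof}
In the chart, the line of $x$ in $V_\alpha$ is spanned by a vector $e_\alpha(x)$ depending polynomially on $x$. The polynomials $D_{\alpha,s}=\|s_\alpha e_\alpha\|^2/\|s_\alpha\|^2$ have bounded degree, and $D_{\alpha,s}\asymp1$ on $\Omega$ by Lemma \ref{l:contraction}. Up to a constant, $F_{\xi,s,s'}$ is a linear combination of the functions $\log(D_{\alpha,s}/D_{\alpha,s'})$. Hence every $F\in\mathscr E$ satisfies
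\begin{equation}\label{e:rational}
dF=\varpi/D,
\end{equation}
where $D$ is a polynomial and $\varpi$ a polynomial $1$-form, both of bounded degree, and $D\asymp1$ on $\Omega$.

i) The upper bound follows from the contraction of $s$. The map $s^{-1}$ is $e^{C|s|}$-Lipschitz on $\F$, so $s\Omega$ contains a ball of radius $e^{-C|s|}$. For polynomials of bounded degree, the supremum on a ball of radius $t$ in $\Omega$ is at least $ct^C$ times the supremum on $\Omega$. The lower bound follows from (\ref{e:rational}) and the chain rule.

ii) Otherwise there are $F_j\in\mathscr E$ with $[F_j]=1$ for which the double integral tends to $0$. By (\ref{e:rational}), after subtracting constants, a subsequence converges in $\mathrm C^1(\Omega)$ to a nonconstant real analytic function $F$ that vanishes on $\supp\nu$.

Let $g\in S$ be loxodromic. Its attracting flag is $z_g\in\supp\nu$. In exponential coordinates centered at $z_g$ on its basin of attraction, $g$ is linear. It is the commuting product of a map $g_e$ in a compact group and of a diagonal map with entries in $(0,1)$. The latter multiplies each monomial by a number $e^{-b}$. Let $b$ be the least exponent occurring in the Taylor series of $F$, and let $F_b\neq0$ be the polynomial formed by the corresponding terms. Choose $n_j\to\infty$ with $g_e^{n_j}\to1$. Taylor's formula gives $e^{n_jb}F(g^{n_j}x)\to F_b(x)$ for every $x$ in the basin. So $F_b$ vanishes on the part of $\supp\nu$ in the basin. This is impossible, because $\supp\nu$ is $S$-invariant and hence Zariski-dense.

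iii) For $g\in S$, let $\beta_g(x)=\lim_k(\sigma(g^k,x)-\sigma(g^k,x^+))$. By the cocycle relation and contraction, the limit exists and
\begin{equation}\label{e:beta}
\sigma(s,x)-\sigma(s,x^+)=\beta_g(x)+O(10^{-k})\quad\text{for all }s\in Sg^k.
\end{equation}
The function $\sigma(g,x)+\beta_g(gx)-\beta_g(x)$ is constant, and its value at $z_g$ is $\lambda_\theta(g)$. If $\ps\xi{\beta_g}|_\Omega$ is independent of $g\in S$, it follows that $\ps\xi{\lambda(\cdot)}$ is additive on $S$, and so $\xi=0$ by Theorem \ref{t:benoist}.

By compactness of the unit sphere, there are thus finitely many triples $(g,g',x)\in S\times S\times\Omega$ such that each $\xi$ satisfies $|\ps\xi{\beta_g(x)-\beta_{g'}(x)}|\geq c\|\xi\|$ for one of them. Fix $k$ large. By (\ref{e:beta}), one has $[F_{\xi,s,s'}]\geq c\|\xi\|/2$ whenever $s\in Sg^k$ and $s'\in Sg'^k$. Finally $w(\cA^n\cap Sg^k)\geq cw(g^k)$ for large $n$, and similarly for $g'$.
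\end{proof}

\begin{lema}\label{l:cramer}
There is $A>0$ such that, for large $R$ and every $F\in\mathscr E$ with $1\leq[F]\leq R$, one has $|\nu(e^{iF})|\leq1-(\log R)^{-A}$.
\end{lema}

\begin{proof}
If $F'\in\mathscr E$ and $[F']\leq1$, then Lemma \ref{l:family} ii) gives
\begin{equation}\label{e:small}
1-|\nu(e^{iF'})|\geq\frac12\iint\big(1-\cos(F'(x)-F'(x'))\big)d\nu(x)d\nu(x')\geq c[F']^2.
\end{equation}
Choose $n=O(\log R)$ such that $[F\circ s]<1$ for all $s\in\cA^n$. For each word $g_1\cdots g_n$, take its shortest prefix $s=g_1\cdots g_j$ with $[F\circ s]<1$, and let $\mathcal W$ be the set of these prefixes. Stationarity gives $s_*(\pi_s\nu)=\sum_{g\in\cA}(sg)_*(\pi_{sg}\nu)$, and therefore
$$\nu=\sum_{s\in\mathcal W}s_*(\pi_s\nu).$$

Give each $s\in\cA^n$ the probability $\nu(\pi_s)$. By (\ref{e:moments}), the probability that some letter $g$ has $|g|>D\log\log R$ is at most $Cn(\log R)^{-2\delta_0D}$. This is less than $1/2$ for a suitable constant $D$. Apply Lemma \ref{l:family} i) to the last letter of $s\in\mathcal W$. We find that the elements of $\mathcal W$ with $[F\circ s]\geq(\log R)^{-CD}$ have total mass $\sum\nu(\pi_s)\geq1/2$. If $\vartheta$ is an argument of $\nu(e^{iF})$, then
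$$1-|\nu(e^{iF})|=\int(1-\cos(F-\vartheta))\,d\nu\geq c\sum_{s\in\mathcal W}\nu(\pi_s)\big(1-|\nu(e^{iF\circ s})|\big),$$
and we conclude by (\ref{e:small}).
\end{proof}

\begin{prop}\label{p:resolvent}
There is $A'>0$ such that, if $\|\im\zeta\|$ is large and $\|\re\zeta\|\leq(\log\|\im\zeta\|)^{-A'}$, then $1-L_\zeta$ is invertible and $\|(1-L_\zeta)^{-1}\|\leq\|\im\zeta\|^2$.
\end{prop}

\begin{proof}
Let $\xi\in\fa_\theta$ be large, and consider the norm
$$\|f\|_\xi=\max\Big(\|f\|_\infty,\ \frac{\Lip f}{4C_1(1+\|\xi\|)}\Big).$$
Let $\|f\|_\xi\leq1$. By (\ref{e:LY}), for $n\geq1$ the two entries of $\|P_\xi^nf\|_\xi$ are at most $1$ and $1/2$ respectively. Take $n=\lceil D\log\|\xi\|\rceil$ with $D$ a large constant, and put $f_s=f(sx^+)$. Then
$$P_\xi^nf=\sum_{s\in\cA^n}\pi_s\,e^{i\ps\xi{\sigma(s,\cdot)}}f_s+O(1/\|\xi\|),$$
so that on $\Omega$
$$1-|P_\xi^nf|^2=\sum_{s,s'\in\cA^n}\pi_s\pi_{s'}\Big(1-\re\big(f_s\overline{f_{s'}}e^{iF_{\xi,s,s'}}\big)\Big)+O(1/\|\xi\|).$$
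The terms of the sum are nonnegative, $\pi_s\geq cw(s)$, and $[F_{\xi,s,s'}]\leq C\|\xi\|$. Lemmas \ref{l:family} iii) and \ref{l:cramer} therefore give $\nu(|P_\xi^nf|^2)\leq1-c(\log\|\xi\|)^{-A}$. By Lemma \ref{l:spectrum},
$$|P_\xi^{2n}f|^2\leq P_0^n(|P_\xi^nf|^2)\leq\nu(|P_\xi^nf|^2)+O(1/\|\xi\|)$$
on $B$. Hence $\|P_\xi^{2n}\|_\xi\leq1-c(\log\|\xi\|)^{-A}$, and $\|(1-P_\xi)^{-1}\|_\xi\leq C(\log\|\xi\|)^{A+1}$.

For small real $\eta$, (\ref{e:moments}) gives $\|P_{\xi+i\eta}-P_\xi\|_\xi\leq C\|\eta\|$. The bound on the inverse thus persists, up to a factor $2$, for $\|\eta\|\leq(\log\|\xi\|)^{-A-2}$. Returning to the Lipschitz norm and to $L_\zeta$ costs a factor $C\|\xi\|$.
\end{proof}

\section{The orbital counting problem}\label{s:counting}

\subsubsection*{The main theorem}

We return to an arbitrary Zariski-dense $\theta$-transverse group. If $w(S)<\infty$, then $w(\G)<\infty$ by Lemma \ref{l:ams}, and (\ref{e:negligible}) gives Theorem A with $c_\G=0$. Assume then that $w(S)=\infty$. For $p\in\sP$ and $q\in\sQ$, put
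$$N_{p,q}(T)=\#\{s\in S\cup\{e\}:|psq|\leq T\},$$
$$\mathsf a(p)=\int e^{-\Theta(\sigma(p,y))}H(y)^{-1}d\nu(y),\qquad\mathsf b(q)=w(q)H(qo).$$
Consider the condition
\begin{equation}\label{e:condition}
m<\infty,\qquad\EE\|v_1\|^2<\infty,\qquad\EE v_1=0.
\end{equation}
Set $\kappa=(hm)^{-1}\det(1+hQ/m)^{-1/2}$ if it holds, and $\kappa=0$ otherwise.

\begin{prop}\label{p:count}
One has $e^{-hT}N_{p,q}(T)\leq Cw(p)w(q)$, with $C$ independent of $p$, $q$ and $T$. Moreover $e^{-hT}N_{p,q}(T)\to\kappa\,\mathsf a(p)\mathsf b(q)$ as $T\to\infty$.
\end{prop}

\begin{proof}
Let $z=qo$ and $b(y)=\sigma(p,y)+a_\theta(q)$. The cocycle relation gives $a_\theta(psq)=\sigma(s,z)+b(sz)$. Hence
\begin{equation}\label{e:count}
e^{-hT}N_{p,q}(T)=H(z)\,\EE_z\sum_{n\geq0}\frac{e^{h(t_n-T)}}{H(z_n)}\,\mathbf 1_{\{\|\Sigma_n+b(z_n)\|\leq T\}}.
\end{equation}
A nonzero term satisfies $h(t_n-T)\leq hC_0-\ell(p)-\ell(q)$. Since $t_{n+1}\geq t_n+1$, the sum is at most $Cw(p)w(q)$ along every trajectory. For the same reason, the terms with $t_n-T<-j$ contribute $O(e^{-hj})$.

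If $m=\infty$, the limit is $0$ by Proposition \ref{p:infinite}.

Suppose that $m<\infty$, and that $v_1$ is not integrable or has nonzero mean. Birkhoff's theorem gives $\liminf\|\Sigma_n\|/t_n>1$ almost surely. (In the nonintegrable case, apply it to $\sum_{\alpha\in\theta}\chi_\alpha(\Sigma_n)$, whose increments are bounded below and have infinite mean.) The sum in (\ref{e:count}) then tends to $0$ almost surely, and so does its expectation.

In the remaining case, Theorem \ref{t:renewal} applies. Write (\ref{e:count}) as an integral against $d\sG_{z,T}(y,t,v)$. On $\{t\geq-j\}$, the constraint confines $(t,v)$ to a compact set independent of large $T$. On this set
$$\|(T+t)u+\sqrt Tv+b(y)\|-T\to t+\ps u{b(y)}+\|v\|^2/2$$
uniformly, and the zero set of the limit is negligible for $\nu\otimes\Leb\otimes\mathsf N$. Let $T\to\infty$ and then $j\to\infty$. The limit of (\ref{e:count}) is $0$ if $\EE\|v_1\|^2=\infty$. Otherwise it equals
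$$\frac{H(z)}{hm}\int\frac{e^{-\Theta(b(y))}}{H(y)}\,d\nu(y)\int e^{-h\|v\|^2/2}d\mathsf N(v)=\kappa\,\mathsf a(p)\mathsf b(q).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\Lambda_T$ be the measure on the left side of the statement, and fix $k\geq0$. The elements with at most $2k$ cuts contribute $o(1)$ to $\Lambda_T$, by Lemma \ref{l:weights} and (\ref{e:negligible}). By Proposition \ref{p:factorization}, each of the others is uniquely of the form
$$\g=psq,\qquad p\in\cI\cA^k,\quad s\in S\cup\{e\},\quad q\in\cA^k\cJ.$$
By (\ref{e:additive}), the sets $\cI\cA^k$ and $\cA^k\cJ$ have finite weight, and $\ell\geq hk$ on them. Lemma \ref{l:contraction} ii) gives $d(\g o,po)\leq\eps_k$ and $d(\g^{-1}o,q^{-1}o)\leq\eps_k$, where $\eps_k\to0$. Consider the finite measure
$$\Lambda^k=\kappa\Big(\sum_{p\in\cI\cA^k}\mathsf a(p)\delta_{po}\Big)\otimes\Big(\sum_{q\in\cA^k\cJ}\mathsf b(q)\delta_{q^{-1}o}\Big).$$
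By Proposition \ref{p:count} and dominated convergence, $e^{-hT}N(T)$ tends to the mass $c_\G$ of $\Lambda^k$, which is thus independent of $k$. In the same way, for a Lipschitz function $f$ on $\Xb\times\Xb$,
$$\limsup_{T\to\infty}|\Lambda_T(f)-\Lambda^k(f)|\leq2\eps_kc_\G\Lip f.$$
It follows that $\Lambda_T$ and $\Lambda^k$ converge to a common limit. It is carried by $\Li\times\Li$, and it is a product because each $\Lambda^k$ is. We write it $c_\G\,\mu\otimes\bar\mu$.

Assume that $c_\G>0$. If $\ii\theta=\theta$, then $|\g^{-1}|=|\g|$, so $\bar\mu=\mu$. By Lemma \ref{l:form}, the elements with $a_\theta(\g)$ outside a given open cone around $u$ contribute $o(1)$ to $\Lambda_T$. For fixed $g\in\G$, and $\g\to\infty$ with $a_\theta(\g)/|\g|\to u$, one has
$$|g^{-1}\g|=|\g|+\ps u{\sigma(g^{-1},\g o)}+o(1).$$
The measure $c_\G\,g_*\mu$ is the limit of $e^{-hT}\sum_{|g^{-1}\g|\leq T}\delta_{\g o}$. Using partitions of unity on whose supports $\sigma(g^{-1},\cdot)$ is almost constant, we obtain $dg_*\mu/d\mu=e^{-\Theta(\sigma(g^{-1},\cdot))}$. This is the Patterson--Sullivan property.
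\end{proof}

\begin{obs}\label{o:constant}
The proof shows that $c_\G>0$ if and only if $\sum_{\g\in\G}e^{-\Theta(a(\g))}=\infty$ and (\ref{e:condition}) holds. In that case
$$c_\G=\frac1{hm\sqrt{\det(1+hQ/m)}}\sum_{p\in\cI}\mathsf a(p)\sum_{q\in\cJ}\mathsf b(q).$$
The last two conditions in (\ref{e:condition}) are empty when $\dim\fa_\theta=1$.
\end{obs}

\subsubsection*{The asymptotic expansion}

Let $\G$ be relatively $\theta$-Anosov and $d=\dim\fa_\theta$. Corollary \ref{c:positive} and Remark \ref{o:constant} give $c_\G>0$.

Write $\zeta=\omega u+i\xi$, with $\omega\in\C$ and $\xi\in u^\perp$. The Poincar\'e series
$$\sD(\zeta)=\sum_{\g\in\G}e^{-\ps{hu+\zeta}{a_\theta(\g)}}$$
converges for $\re\omega>0$. Put $f_\zeta=\sum_{p\in\cI}e^{-\ps{hu+\zeta}{\sigma(p,\cdot)}}$. Proposition \ref{p:factorization} gives
$$\sD(\zeta)=\sum_{\g\in\cN}e^{-\ps{hu+\zeta}{a_\theta(\g)}}+\sum_{q\in\cJ}e^{-\ps{hu+\zeta}{a_\theta(q)}}\big[(1-L_\zeta)^{-1}f_\zeta\big](qo).$$
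By (\ref{e:moments}), the sums over $\cN$, $\cI$ and $\cJ$ converge for $\|\re\zeta\|<\delta_0$, and $f_\zeta$ has Lipschitz norm $O(1+\|\zeta\|)$ there.

Near $0$, the leading eigenvalue $\rho(i\zeta)$ of $L_\zeta$ has derivative close to $-m$ in $\omega$. The equation $\rho(i\zeta)=1$ thus defines an analytic function $\omega(\xi)$. By (\ref{e:Q}),
\begin{equation}\label{e:pole}
\omega(\xi)=-Q(\xi)/2m+O(\|\xi\|^3).
\end{equation}
One has $\re\omega(\xi)\leq0$, because $P_{i\zeta}$ strictly contracts the supremum norm when $\re\omega>0$. Let $R(\xi)$ be the residue of $\omega\mapsto\sD(\omega u+i\xi)$ at $\omega(\xi)$. It is analytic in $\xi$. Fix a small $\eps>0$, and put
$$\sD_1(\zeta)=\sD(\zeta)-\mathbf 1_{\{\|\xi\|\leq\eps\}}\frac{R(\xi)}{\omega-\omega(\xi)}.$$
By Lemma \ref{l:spectrum} and Proposition \ref{p:resolvent}, $\sD_1$ is holomorphic in $\omega$, and is $O((1+\|\zeta\|)^3)$, in the region
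\begin{equation}\label{e:region}
|\re\omega|\leq c\big(\log(2+\|\im\zeta\|)\big)^{-A'}.
\end{equation}
For $x=tu+v$ with $v\in u^\perp$, define
$$\Psi(x)=(2\pi)^{1-d}\int_{\|\xi\|\leq\eps}R(\xi)\,e^{t\omega(\xi)+i\ps\xi v}d\xi.$$
When $d=1$, the integral means evaluation at $\xi=0$.

\begin{prop}\label{p:mainterm}
There is $\eta>0$ such that
$$N(T)=\int_{\|x\|\leq T}e^{\Theta(x)}\Psi(x)\,dx+O(T^de^{hT-T^\eta}).$$
\end{prop}

\begin{proof}
Choose $\eta\in(0,1/2)$ with $A'\eta<1/2$, and let $\delta=e^{-T^\eta}$. Let $\varphi\geq0$ be a smooth function of integral one, supported in the unit ball of $\fa_\theta$. Its transform $\tilde\varphi(\zeta)=\int e^{-\ps\zeta x}\varphi(x)dx$ decays faster than any power of $\|\im\zeta\|$, for bounded $\re\zeta$. Consider the density
$$M(x)=\delta^{-d}\sum_{\g\in\G}w(\g)\,\varphi\big((x-a_\theta(\g))/\delta\big).$$
Fourier inversion gives
$$M(x)=(2\pi)^{-d}\int_{\re\zeta=u/T}e^{\ps\zeta x}\,\sD(\zeta)\,\tilde\varphi(\delta\zeta)\,d\im\zeta.$$
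On the domain of integration, $|\sD|\leq\sD(u/T)=O(T)$, and so $\sD_1=O(T)$.

Let $T/2\leq t\leq2T$, and consider first the contribution of $\sD_1$. The part where $\max(|\im\omega|,\|\xi\|)\geq\delta^{-2}$ is $O(\delta)$, by the decay of $\tilde\varphi$. In the other part we move $\omega$ to the line $\re\omega=-T^{-1/2}$, which (\ref{e:region}) allows. The horizontal sides contribute $O(\delta)$, again by the decay of $\tilde\varphi$. The new vertical side contributes $O(\delta^{-C}e^{-\sqrt T/2})=O(\delta)$.

For the polar part, we move $\omega$ to the line $\re\omega=-1$. The new line contributes $O(\delta^{-1}e^{-T/2})$. The residues give $\Psi(x)+O(\delta)$, since $\tilde\varphi(\delta\zeta)=1+O(\delta)$ at the poles. Thus, uniformly in $v$,
$$M(x)=\Psi(x)+O(\delta)\qquad(T/2\leq t\leq2T).$$

The definition of $M$ gives
$$e^{-h\delta}\int_{\|x\|\leq T-\delta}e^{\Theta(x)}M(x)\,dx\leq N(T)\leq e^{h\delta}\int_{\|x\|\leq T+\delta}e^{\Theta(x)}M(x)\,dx.$$
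The region $t\leq T/2$ contributes $O(e^{3hT/4})$ to these integrals, because the critical exponent of $\ell$ is at most $1$. Finally $|e^{\Theta(x)}\Psi(x)|\leq Ce^{h\max(t,0)}$, as $-h<\re\omega(\xi)\leq0$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem B]
It remains to expand the integral in Proposition \ref{p:mainterm}. Let $\zeta_\xi=(h+\omega(\xi))u+i\xi$, and let $k(\xi)$ be the square root of $\ps{\zeta_\xi}{\zeta_\xi}$ close to $h$. By (\ref{e:pole}),
$$k(\xi)=h-\frac{Q(\xi)}{2m}-\frac{\|\xi\|^2}{2h}+O(\|\xi\|^3).$$
Let $\mathsf v$ be the volume of the unit ball of $\R^{d-1}$. Rotation invariance for real vectors, followed by analytic continuation, gives
$$\int_{\|x\|\leq T}e^{\ps{\zeta_\xi}x}dx=\mathsf v\int_{-T}^Te^{k(\xi)t}(T^2-t^2)^{\frac{d-1}2}dt.$$
With $t=T-y$, the right side becomes
$$\mathsf v\,e^{k(\xi)T}(2T)^{\frac{d-1}2}\int_0^{2T}e^{-k(\xi)y}\,y^{\frac{d-1}2}\Big(1-\frac y{2T}\Big)^{\frac{d-1}2}dy.$$
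Expand the last factor by Taylor's formula. We obtain analytic functions $b_j$ such that, for every $n$,
$$e^{-hT}N(T)=T^{\frac{d-1}2}\int_{\|\xi\|\leq\eps}e^{T(k(\xi)-h)}\Big(\sum_{j=0}^n\frac{b_j(\xi)}{T^j}+O(T^{-n-1})\Big)d\xi+O(T^de^{-T^\eta}),$$
where the inner remainder is uniform in $\xi$.

The Hessian of $k$ at $0$ is real and negative definite, and $\re k(\xi)\leq h-c\|\xi\|^2$ for $\|\xi\|\leq\eps$. Laplace's method therefore applies. The substitution $\xi=\xi'/\sqrt T$ absorbs the factor $T^{(d-1)/2}$, and Taylor's formula gives an expansion in powers of $T^{-1/2}$. The coefficient of an odd power is the integral of an odd polynomial against a centered Gaussian, so it vanishes. The remaining coefficients are real because $N(T)$ is, and the constant one is $c_\G$ by Theorem A.
\end{proof}

\end{document}
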